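\documentclass[12pt]{amsart}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\ev}{\operatorname{ev}}
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1}\ \itshape}{\par\medskip}

\begin{document}

\title[Maps from teardrops to orbifolds]{On maps from teardrops to orbifolds:\\ a characterization of weighted projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study holomorphic maps from a sphere with one orbifold point into a projective orbifold, and extend the theorems of Mori and of Cho, Miyaoka and Shepherd-Barron to orbifolds with arbitrary isotropy groups. An orbifold of dimension $n$ is a finite quotient of a weighted projective space if and only if its tangent bundle is ample, and if and only if it is Fano and every such map has index at least $n+1$. As an application, we prove Shokurov's conjectured characterization of smooth points by minimal log discrepancies for isolated quasi-homogeneous singularities of every dimension.
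\end{abstract}

\maketitle

\section{Introduction}

A complex manifold can often be recognized from the space of holomorphic spheres in it. Mori \cite{Mo} showed in this way that $\P^n$ is the only projective manifold with ample tangent bundle. Cho, Miyaoka and Shepherd-Barron \cite{CMS} (see also \cite{Ke}) strengthened this: $\P^n$ is the only Fano $n$-fold on which every rational curve has anticanonical degree at least $n+1$.

Here we prove both theorems for orbifolds. The role of $\P^n$ passes to the weighted projective spaces and their finite quotients, and the role of the sphere passes to Thurston's teardrop.

\medskip

{\it Maps from orbifold spheres.}
Such arguments need maps along which the tangent bundle can be pulled back, so that the maps have a deformation theory. Chen \cite{C} constructed spaces of such maps between orbifolds, motivated by orbifold Gromov--Witten theory \cite{CR} and by the use of holomorphic curves to identify symplectic $4$-orbifolds. These maps are the morphisms of the associated stacks. In the projective setting their moduli spaces were compactified by Abramovich and Vistoli \cite{AV}, and we work in that setting.

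\medskip

{\it Earlier characterizations.}
He and Sun \cite{HS} proved by Ricci flow that a compact K\"ahler orbifold of positive bisectional curvature is a finite quotient of a weighted projective space. Their hypothesis implies that the tangent bundle is ample. Bend-and-break for orbifolds was developed by J.-C.~Chen and Tseng \cite{CT}. Li and Zhou \cite{LZ} used it to produce orbifold rational curves of bounded index on every Fano orbifold, and conjectured that this index characterizes the finite quotients of weighted projective spaces.

The proofs in \cite{CMS,Ke} study the curves through a {\it general} point, where all of them are free. In an orbifold the relevant curves pass through an orbifold point, which may be isolated. That point cannot be moved into general position, so a different argument is needed.

\medskip

{\it Minimal log discrepancies.}
Shokurov \cite{Sh} conjectured that the minimal log discrepancy at a singular point of a $d$-dimensional variety is at most $d-1$. At a smooth point it equals $d$. For isolated Fano cone singularities, Li and Zhou \cite{LZ} proved the bound $d$, and observed that their conjecture would show that it is attained only at smooth points.

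\medskip

{\it Statement of the results.}
An {\it orbifold} $X$ is a connected smooth proper Deligne--Mumford stack over $\C$ with trivial generic isotropy and projective underlying space $|X|$. Isotropy along divisors is allowed. A vector bundle on $X$ is {\it ample} if its pull-back to a projective variety finite and surjective over $X$ is ample, and $X$ is {\it Fano} if $-K_X$ is ample. We write $\P(a_0,\dots,a_n)$ for the orbifold quotient of $\C^{n+1}\setminus 0$ by $\C^*$ with positive weights $a_i$ of greatest common divisor $1$.

For $r\geq1$ let $C_r=\P(1,r)$, with coordinates $x,y$ of weights $1,r$. The point $\infty=\{x=0\}$ has isotropy group $\mu_r$, and all other points have trivial isotropy. Let $\xi$ be the character of $\mu_r$ on the tangent line at $\infty$.

\begin{stmt}{Definition 1.1}
A teardrop in $X$ is a nonconstant map $f:C_r\to X$, for some $r\geq 1$, which is injective on isotropy groups. If $\mu_r$ acts on $(f^*T_X)_\infty$ by the characters $\xi^{a_1},\dots,\xi^{a_n}$, where $1\leq a_i\leq r$, the index of $f$ is
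$$
\lambda(f)=-K_X\cdot f+\sum_{i=1}^n\Big(1-\frac{a_i}{r}\Big).
$$
\end{stmt}

The index is an integer, namely the expected dimension of the space of deformations of $f$ with $f(\infty)$ fixed. The sum is a Chen--Ruan degree shifting number, and vanishes when $r=1$. For example, a line through the vertex of $\P(1,1,2)$ has index $2+1=3$.

\begin{stmt}{Theorem 1.2}
For an orbifold $X$ of dimension $n\geq 1$ the following are equivalent.
\begin{itemize}
\item[(1)] The tangent bundle $T_X$ is ample.
\item[(2)] $X$ is Fano, and every teardrop in $X$ has index at least $n+1$.
\item[(3)] $X$ is the orbifold quotient of some $\P(a_0,\dots,a_n)$ by a finite group.
\end{itemize}
\end{stmt}

The main step needs only one teardrop. Fix an ample line bundle $L$ on $|X|$, and call the positive integer $L\cdot f$ the {\it degree} of $f$.

\begin{stmt}{Theorem 1.3}
Let $X$ be an orbifold of dimension $n\geq2$. Suppose that some teardrop in $X$ has the smallest degree among all teardrops and has index at least $n+1$. Then $X$ has a finite orbifold covering by a weighted projective space.
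\end{stmt}

For the application, let $\mld_o(Y)$ denote the infimum of the log discrepancies of the prime divisors over $Y$ with center $o$.

\begin{stmt}{Theorem 1.4}
Let $Y=\Spec\bigoplus_{k\geq0}R_k$, with $R_0=\C$, be a normal $\mathbb Q$-Gorenstein variety of dimension $d\geq2$ which is smooth away from its vertex $o$. If $\mld_o(Y)>d-1$, then $Y$ is smooth.
\end{stmt}

\noindent{\bf Remark 1.5}
(1) The implication $(1)\Rightarrow(3)$ of Theorem 1.2 is Hartshorne's conjecture for orbifolds, and it contains the theorem of He and Sun quoted above. The implication $(2)\Rightarrow(3)$ is the characterization proposed by Li and Zhou. The bound in Theorem 1.4 is sharp, as ordinary double points show.

(2) The new step is the following. The curves of minimal degree through a point define a multivalued vector field on $X$. We lift it to the Atiyah bundle of $L$ and multiply its branches together. On a general curve of the family this product has to be constant, so the branches never collide. They therefore become single-valued on an unramified covering of $X$. The base point need not be general. For Fano manifolds this gives another proof of the theorem of \cite{CMS}.

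(3) Restricting the Atiyah bundle to minimal rational curves is an idea used in \cite{ADK}. Recognizing projective space from a derivation of negative degree goes back to Mori--Sumihiro \cite{MS} and Wahl \cite{W}, and Lemma 3.1.2 is an orbifold version of their argument.
\hfill$\Box$

\medskip

Section 2 treats bundles on a teardrop and constructs the family of teardrops of minimal degree. In \S3.1 we prove two lemmas. Theorems 1.3, 1.2 and 1.4 are then proved in \S3.2, \S3.3 and \S3.4.

\section{Spaces of teardrops}

\subsection{Bundles on a teardrop}

Every vector bundle on $C_r$ is a direct sum of line bundles $\O(k)$; see \cite{MT}. The bundle $\O(k)$ has degree $k/r$, and its sections are the polynomials in $x,y$ of weight $k$. Its Euler characteristic is $\lfloor k/r\rfloor+1$, which equals $h^0(\O(k))$ when $k\geq0$. The tangent bundle of $C_r$ is $\O(r+1)$, the ideal of $\infty$ is $\O(-1)$, and $\O(r)$ is the pull-back of $\O_{\P^1}(1)$ from the underlying curve.

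For a teardrop $f$ write $f^*T_X=\bigoplus\O(k_i)$, so that $k_i\equiv a_i$ modulo $r$. Then
$$
\lambda(f)=\sum_{i=1}^n\Big(\Big\lfloor\frac{k_i-1}{r}\Big\rfloor+1\Big)=\chi\big(f^*T_X(-1)\big).
\leqno(2.1.1)
$$
We call $f$ {\it positive} if all $k_i\geq1$.

\begin{stmt}{Lemma 2.1.1}
If $f$ is positive, then $\lambda(f)=n+h^0(f^*T_X(-r-1))\geq n+1$.
\end{stmt}

\begin{proof}
For $k\geq1$ we have $h^0(\O(k-r-1))=\lfloor(k-1)/r\rfloor$, which gives the equality. The differential $df$ is a nonzero section of $f^*T_X(-r-1)$.
\end{proof}

For a line bundle $L$ on $X$, let $L^\times$ be the complement of the zero section in $L^{-1}$. Sections of $L^k$ are then functions of weight $k$ on $L^\times$. The {\it Atiyah bundle} $\E_L$ is the bundle on $X$ whose sections are the $\C^*$-invariant vector fields on $L^\times$. It is an extension
$$
0\to\O_X\to\E_L\to T_X\to0,
\leqno(2.1.2)
$$
where $\O_X$ is spanned by the Euler field. Vectors in this subbundle are called {\it vertical}. The power map $L^\times\to(L^k)^\times$ identifies $\E_L$ with $\E_{L^k}$ and preserves the vertical subbundles.

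\begin{stmt}{Lemma 2.1.2}
Let $f$ be positive with $\lambda(f)=n+1$, and let $L\cdot f\neq0$. Then $f^*\E_L(-r)$ is the direct sum of a trivial bundle and line bundles of negative degree.
\end{stmt}

\begin{proof}
It suffices to show that $H^0(f^*\E_L(-r-1))=0$. By (2.1.2), this space is the kernel of the connecting map
$$
H^0(f^*T_X(-r-1))\to H^1(\O(-r-1)).
$$
By Lemma 2.1.1, the source is spanned by $df$. The image of $df$ is the class of the Atiyah sequence of $f^*L$ on $C_r$. This class is nonzero, because a line bundle of nonzero degree has no holomorphic connection.
\end{proof}

\subsection{Teardrops of minimal degree}

In this subsection the ground field may be any algebraically closed field in which the orders of the isotropy groups are invertible. Formula (2.1.1) remains valid.

We use the following theorem \cite[Theorem 1.4.1]{AV}. Consider maps to $X$, injective on isotropy groups, from nodal curves of genus $g$ with $k$ markings. The curves have orbifold structure only at the markings and the nodes, and the underlying maps to $|X|$ are stable of degree $\ell$. These maps form a proper algebraic stack $\K_{g,k}(X,\ell)$ with projective coarse space, and $\K_{g,k}(X,\ell)\to\K_{g,k}(|X|,\ell)$ is quasi-finite. The same holds over a Noetherian base on which the isotropy orders are invertible.

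A smooth rational component that has one node and no marking will be called a {\it leaf}. By stability, the restriction of a stable map to a leaf is a teardrop.

\begin{stmt}{Proposition 2.2.1}
Let $f_0:C_r\to X$ be a teardrop of minimal degree $\ell$, and put $q=f_0(\infty)$. There is a family of teardrops $f:C_r\to X$, containing $f_0$ and parametrized by a normal projective variety $M$, with the following properties.
\begin{itemize}
\item[(a)] $\dim M\geq\lambda(f_0)-2$, and every member has degree $\ell$ and index $\lambda(f_0)$.
\item[(b)] The underlying curves form a $\P^1$-bundle $\pi:U\to M$, with a section $\sigma$ given by $\infty$.
\item[(c)] The evaluation map $\ev:U\to|X|$ sends $\sigma$ to $q$, and it contracts no irreducible curve that is not contained in $\sigma$.
\end{itemize}
Consequently $\lambda(f_0)\leq n+1$. If equality holds, then $\ev$ is surjective and is finite over $|X|\setminus\{q\}$.
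\end{stmt}

\begin{proof}
Every point of $\K=\K_{0,1}(X,\ell)$ has irreducible domain. Otherwise the dual tree has at least two ends. One of them is a leaf, and by minimality it carries the whole degree. Any other end is then contracted and has at most two special points, contrary to stability.

Deformations of $f_0$ with fixed domain have tangent space $H^0(f_0^*T_X)$ and obstruction space $H^1(f_0^*T_X)$; see \cite{Ol}. The automorphism group of $(C_r,\infty)$ has dimension $2$. Hence $\K$ has dimension at least $\chi(f_0^*T_X)-2$ at $f_0$.

Near $f_0$, the image of $\infty$ stays in the fixed locus of $\mu_r$ in a chart at $q$. This locus has dimension
$$
\#\{i:a_i=r\}=\chi(f_0^*T_X)-\lambda(f_0).
$$
So the closed substack of $\K$ defined by $f(\infty)=q$ has a component through $f_0$ of dimension at least $\lambda(f_0)-2$. Let $M$ be a normal projective variety finite and surjective over this component, which exists by \cite[Theorem 2.7]{EHKV}. The integer $r$ and the Euler characteristic (2.1.1) are constant on $M$. This gives (a), (b) and the first part of (c).

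Suppose that $\ev$ contracts an irreducible curve $\Gamma\not\subset\sigma$. It is not a fiber of $\pi$, since $\ell>0$. Pull $U$ back to the normalization $B$ of $\Gamma$. We obtain a ruled surface $U_B$ with two distinct contracted sections, still denoted by $\sigma$ and $\Gamma$. The nef class $D=\ev^*L$ has positive degree on the fibers and degree zero on both sections. Hence $\sigma$ and $\Gamma$ are numerically equivalent, and $\sigma^2=\sigma\cdot\Gamma\geq0$. By the Hodge index theorem $D^2=0$, so $\ev(U_B)$ is a curve.

The preimages of two general points of this curve contain two further contracted curves, disjoint from each other and from $\sigma$. After another finite base change we have three disjoint contracted sections, one of which is $\sigma$. They give an isomorphism $U_B\cong B\times\P^1$. Every constant section is numerically equivalent to $\sigma$ and is therefore contracted. Thus the underlying pointed maps to $|X|$ are constant along $B$. This is impossible, since $B\to M$ is nonconstant and $M\to\K_{0,1}(|X|,\ell)$ is quasi-finite.

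By (c), $\dim M+1=\dim U\leq n$. The last assertions follow.
\end{proof}

The next statement is due to Li and Zhou \cite{LZ}. We include a proof, which follows Mori's method.

\begin{stmt}{Proposition 2.2.2}
Every complex Fano orbifold contains a teardrop.
\end{stmt}

\begin{proof}
Spread $X$ out to a smooth proper family of Fano orbifolds over a finitely generated subring $A\subset\C$ in which the isotropy orders are invertible. Measure degrees by a fixed positive multiple of $-K$ that descends to the underlying spaces. Let $X'$ be a geometric fiber over a closed point of $\Spec A$. We first show that $X'$ contains a teardrop.

Choose a nonconstant map $h:B\to X'$ from a smooth projective curve of genus $g$, and a point $b\in B$. If $g=0$ we are done. Otherwise compose $h$ with a power of Frobenius, so that
$$
\chi(h^*T_{X'}(-b))=-K_{X'}\cdot h-ng>0.
$$
Then $h$ moves in a nonconstant one-parameter family with $h(b)$ fixed. By quasi-finiteness, the underlying maps to $|X'|$ also vary.

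The graphs are stable maps to $X'\times B$. After a finite base change they extend over a smooth complete curve $T$. If all fibers were irreducible, we would get a morphism $B\times T\to|X'|$ contracting $\{b\}\times T$, and the family would be constant by the rigidity lemma. So some fiber is reducible. It consists of a copy of $B$ with rational trees attached, and any leaf of these trees is a teardrop in $X'$.

By Proposition 2.2.1, a teardrop $f$ of minimal degree in $X'$ satisfies $-K_{X'}\cdot f\leq\lambda(f)\leq n+1$. The stack of one-pointed genus zero stable maps with $0<-K\cdot f\leq n+1$ is of finite type over $A$. Its image in $\Spec A$ contains every closed point, hence the generic point. So there is such a stable map to $X$. Either it or one of its leaves is a teardrop.
\end{proof}

\section{Structure of orbifolds with teardrops of large index}

From now on the ground field is $\C$.

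\subsection{Two preliminary lemmas}

\begin{stmt}{Lemma 3.1.1}
Let $\pi:U\to M$ be a $\P^1$-bundle with a section $\sigma$ over a normal projective variety. Let $h:U\to V$ be a generically finite surjection onto a normal projective variety, with $h(\sigma)$ a point. Then every line bundle on $V$ of degree zero on the fibers of $\pi$ is torsion. In particular, every nonzero effective $\mathbb Q$-Cartier divisor on $V$ meets the image of every fiber.
\end{stmt}

\begin{proof}
If $\O(D)$ has degree zero on the fibers, then $h^*\O(D)$ is pulled back from $M$. It is trivial on $\sigma$, hence trivial. So $(\deg h)D=h_*h^*D$ is principal. A nonzero effective divisor on a projective variety is not torsion, which gives the last assertion.
\end{proof}

\begin{stmt}{Lemma 3.1.2}
Let $S$ be an orbifold of dimension $n$ with an ample line bundle $\Lambda$. Suppose that $\E_\Lambda\otimes\Lambda^{-1}$ has a section $\delta$ which is nonzero and vertical at some point $q$. Then $S$ has a finite orbifold covering by a weighted projective space.
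\end{stmt}

\begin{proof}
Put $P=\Lambda^\times$ and let $\theta$ be its Euler field. Put $R=\bigoplus_{k\geq0}H^0(S,\Lambda^k)$ and $Z=\Spec R$. The underlying space of $P$ is the complement of the vertex $o$ in $Z$.

All orbifolds in this proof are effective. Hence a continuous map between their underlying spaces is an unramified orbifold map as soon as it lifts locally to biholomorphisms of charts. We call such a map {\it \'etale}. Local flows of holomorphic vector fields are \'etale.

\smallskip
{\it A slice.}
The section $\delta$ is a vector field of weight $-1$ on $P$. It acts on $R$ as a derivation of degree $-1$, which is locally nilpotent. Along the fiber of $P$ over $q$, with linear coordinate $u$, it is a nonzero multiple of $\partial/\partial u$. Choose $h\in R_k$, $k>0$, not vanishing at $q$. On this fiber $h$ is a nonzero multiple of $u^k$, so $\delta^kh\in R_0=\C$ is nonzero. Therefore
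$$
t=\delta^{k-1}h/\delta^kh\in R_1
\quad\text{satisfies}\quad \delta t=1.
$$
Taylor's formula gives $R=A[t]$, where $A=\ker\delta$ is graded and $A_0=\C$. Thus
$$
Z=Z_1\times\C,\qquad Z_1=\Spec A,\qquad \delta=\partial/\partial t,\qquad o=(o_1,0),
$$
where $o_1$ is the vertex of $Z_1$.

Let $Q=\{t=1\}\subset P$. This is a smooth effective suborbifold transverse to $\delta$, with underlying space $Z_1$. The field $v=\theta-t\delta$ commutes with $\delta$ and is tangent to $Q$. On $Z_1$ it is the Euler field of $A$. So its flow $e^{sv}$ on $Q$ is complete, has period $2\pi i$, and contracts $Q$ to $p=(o_1,1)$ as $s\to-\infty$ along the real axis.

\smallskip
{\it Linearization.}
Let $\varphi_0$ be a chart of $Q$ centered at $p$, with group $G$. The lift of $v$ to this chart vanishes at the origin. Its flow at time $2\pi i$ covers the identity, so it agrees near the origin with an element of $G$. Hence the flow at imaginary times is a holomorphic circle action. By averaging, we may choose the coordinates so that
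$$
v=\sum_{j=1}^n w_jz_j\frac{\partial}{\partial z_j},\qquad w_j\in\mathbb Q .
$$
The point $p$ has arbitrarily small neighborhoods that are invariant under $e^{sv}$ for $s\leq0$, and these are contracted to $p$. So all $w_j>0$. Now define
$$
\varphi(z)=e^{sv}\varphi_0(e^{-sw_1}z_1,\dots,e^{-sw_n}z_n),\qquad s\gg0 .
$$
This is independent of $s$. It is an \'etale map $\C^n\to Q$ that carries $\sum w_jz_j\partial/\partial z_j$ to $v$, and $\varphi^{-1}(p)=\{0\}$.

\smallskip
{\it The covering.}
Define $F:(\C^n\times\C)\setminus0\to P$ on underlying spaces by
$$
F(z,u)=(\varphi(z),u)\in Z_1\times\C .
$$
The value is never $o$. Locally $F(z,u)=e^{(u-1)\delta}\varphi(z)$, where the flow is taken along a path from $1$ to $u$ that avoids $0$ when $z=0$. Hence $F$ is \'etale. It carries $\sum w_jz_j\partial/\partial z_j+u\,\partial/\partial u$ to $v+t\delta=\theta$.

Let $m$ be the least common denominator of the $w_j$. Small transversals to the orbits of these two fields are charts of $\P(mw_1,\dots,mw_n,m)$ and of $S$, respectively. So $F$ induces an \'etale map
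$$
\P(mw_1,\dots,mw_n,m)\to S .
$$
Its source is compact and its target is connected, so it is a finite covering.
\end{proof}

\subsection{Proof of Theorem 1.3}

Let $f_0$ be the given teardrop. We use the notation of Proposition 2.2.1 and write $\E=\E_L$. By that proposition, all members of the family have index exactly $n+1$, and $\ev$ is surjective and finite over $|X|\setminus\{q\}$. Let $d$ be the degree of $\ev$.

The curves $C_r$ have no orbifold points away from $\infty$. So on $U^\circ=U\setminus\sigma$ the evaluation is a map to the orbifold $X$ itself.

\medskip
{\it Step 1. A general member $f$ of the family is positive.}

Locally on $M$ the family of pointed curves is $C_r\times M$. A tangent vector at a smooth point $f\in M$ therefore gives a section of $f^*T_X$. This section vanishes at $\infty$, because the image of $\infty$ is always $q$. The images under $df$ of vector fields on $C_r$ that vanish at $\infty$ are also sections of $f^*T_X(-1)$.

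At a general point of $U^\circ$ the differential of $\ev$ is surjective, so these sections span the fiber of $f^*T_X$ there. Hence $f^*T_X(-1)$ is generically generated by global sections. This means that all $k_i\geq1$.

\medskip
{\it Step 2. The product of the tangent fields.}

Let $\nu$ be the normal bundle of $\sigma$, regarded as a line bundle on $M$, and let $T_\pi$ be the relative tangent bundle. Comparing degrees on the fibers and restrictions to $\sigma$ gives
$$
\ev^*L\cong\O(\ell\sigma)\otimes\pi^*\nu^{-\ell},\qquad
T_\pi\cong\O(2\sigma)\otimes\pi^*\nu^{-1}.
$$
On $U^\circ$ we therefore have
$$
\ev^*L\cong\pi^*\nu^{-\ell}\cong T_\pi^{\ell}.
\leqno(3.2.1)
$$
The first isomorphism gives $\ev^*L$ a connection along the fibers of $U^\circ\to M$. Lift tangent vectors horizontally and push them forward to $L^\times$. This gives a homomorphism
$$
\eta:T_\pi\to\ev^*\E\quad\text{on }U^\circ
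$$
that lifts the differential of $\ev$ along the fibers. In particular $\eta\neq0$. By the second isomorphism in (3.2.1), $\eta^\ell$ is a section of $\ev^*(\Sym^\ell\E\otimes L^{-1})$.

Over $X\setminus\{q\}$ the map $\ev$ is finite of degree $d$, so we may take the norm of $\eta^\ell$. Explicitly, trivialize $\E$ and $L$ on a smooth affine \'etale chart of $X\setminus\{q\}$. Then $\eta^\ell$ is a polynomial whose coefficients are integral over the coordinate ring of the chart. The chart is normal, so the norm of this polynomial has regular coefficients. These local norms agree on overlaps. Since $n\geq2$, they extend across $q$ to a nonzero section
$$
N\in H^0(X,\Sym^{\ell d}\E\otimes L^{-d}).
$$
At a general point $z\in X$,
$$
N(z)=\prod_{u\in\ev^{-1}(z)}\eta(u)^\ell .
\leqno(3.2.2)
$$
Being a product of linear factors is a closed condition, so $N(z)$ is such a product for every $z\in X$.

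\medskip
{\it Step 3. The factors of $N$ form an unramified covering of $X$.}

On the locus $N\neq0$, the number of pairwise nonproportional linear factors of $N(z)$ is lower semicontinuous. Let $e$ be its maximum, and let $X^\circ$ be the Zariski open set where it is attained.

Let $f$ be a general member of the family. It is positive by Step 1, and it meets $X^\circ$. Since $f^*L\cong\O(\ell r)$, we have
$$
f^*N\in H^0\big(C_r,\Sym^{\ell d}(f^*\E(-r))\big).
$$
Put $W=H^0(f^*\E(-r))$. By Lemma 2.1.2, $f^*\E(-r)$ is the sum of $W\otimes\O$ and line bundles of negative degree. In its symmetric power, every summand outside $\Sym^{\ell d}W\otimes\O$ has negative degree and so has no sections. Therefore
$$
f^*N\in\Sym^{\ell d}W .
\leqno(3.2.3)
$$
Thus $N$ is a {\it constant} polynomial along $f$. It is nonzero and has $e$ distinct factors at one point of $C_r$, hence at every point, including $\infty$. So $f(C_r)\subset X^\circ$.

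Every divisor on $|X|$ is $\mathbb Q$-Cartier. By Lemma 3.1.1, the complement of $X^\circ$ contains no divisor, so it has codimension at least $2$.

Let $S^\circ$ be the reduced closed substack of the bundle of lines in $\E|_{X^\circ}$ consisting of the lines that divide $N$. The linear factors, counted with multiplicity, vary continuously, and the number of distinct ones is constant. So in a small chart they are given by $e$ continuous maps with disjoint analytic graphs, and these maps are holomorphic. Hence $S^\circ\to X^\circ$ is finite and \'etale. By the Zariski--Nagata purity theorem, it extends to a finite \'etale covering of $X$.

By (3.2.2), the assignment $u\mapsto\eta(u)$ lifts $\ev$ to this covering on a dense open subset of $U$. Let $S$ be the connected component that receives the lift. Since $U$ is normal and $|S|\to|X|$ is finite, the lift extends to a morphism
$$
h:U\to|S| .
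$$
This morphism is surjective and generically finite, and it contracts $\sigma$ to a point.

From now on $\E$ and $L$ also denote their pull-backs to $S$. The tautological line subbundle of $\E$ over $S\cap S^\circ$ extends to a saturated subsheaf $\Lambda\subset\E$ on $S$. It is reflexive of rank one on a smooth stack, so it is a line bundle.

\medskip
{\it Step 4. The inclusion $\Lambda\to\E$ satisfies the hypotheses of Lemma 3.1.2.}

Let $f$ be general as above. An isomorphism $f^*L\cong\O(\ell r)$ lifts $f$ to an equivariant map $\hat f:\C^2\setminus0\to L^\times$. The vector field $\partial/\partial y$ has weight $-r$, so
$$
w=d\hat f(\partial/\partial y)
$$
is an element of $W$.

On $C_r\setminus\{\infty\}\cong\C$, the nowhere vanishing regular sections of $f^*L$ are the nonzero constant multiples of $x^{\ell r}$. These are therefore the parallel sections for the connection of Step 2, and the horizontal curves are the images of the lines $x=\mathrm{const}\neq0$. So $\eta$ and $w$ span the same line along $C_r\setminus\{\infty\}$. By (3.2.2) and (3.2.3), $w$ is one of the linear factors of the constant polynomial $f^*N$.

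It follows that $w$ defines a lift $\tilde f:C_r\to S\cap S^\circ$ of $f$. This lift agrees with $h$ on the corresponding fiber of $\pi$, and $\tilde f^*\Lambda\cong\O(r)$. Thus $\Lambda$ has degree $1$ on the fibers of $\pi$, while $L$ has degree $\ell$.

A power of $\Lambda$ descends to $|S|$. Applying Lemma 3.1.1 to $h$, we find that $\Lambda^\ell\otimes L^{-1}$ is torsion. Hence $\Lambda$ is ample, and $\E\cong\E_\Lambda$ by an isomorphism that preserves the vertical subbundles. The inclusion $\Lambda\to\E$ becomes a section $\delta$ of $\E_\Lambda\otimes\Lambda^{-1}$.

Finally, along $x=0$ the field $\partial/\partial y$ is a nonzero multiple of the Euler field $x\,\partial/\partial x+ry\,\partial/\partial y$. So $w(\infty)$ is nonzero and vertical, and hence so is $\delta$ at $\tilde f(\infty)$.

By Lemma 3.1.2, $S$ is finitely covered by a weighted projective space. Therefore $X$ is as well. \hfill$\Box$

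\subsection{Proof of Theorem 1.2}

$(3)\Rightarrow(1)$. By the Euler sequence, the tangent bundle of $\P(a_0,\dots,a_n)$ is a quotient of $\bigoplus\O(a_i)$, so it is ample. It is the pull-back of $T_X$ under a finite covering, so $T_X$ is ample.

$(1)\Rightarrow(2)$. The determinant of $T_X$ is ample, so $X$ is Fano. For any teardrop $f$, each summand of $f^*T_X$ is a quotient of an ample bundle and so has positive degree. Thus $f$ is positive, and $\lambda(f)\geq n+1$ by Lemma 2.1.1.

$(2)\Rightarrow(3)$. If $n=1$, then $X$ is either a sphere with at most two orbifold points or a spherical triangle orbifold. In the first case it is a cyclic quotient of a weighted projective line, and in the second it is a finite quotient of $\P^1$.

Let $n\geq2$. By Proposition 2.2.2 there is a teardrop in $X$. Choose one of minimal degree. Theorem 1.3 gives a finite covering $\P(a_0,\dots,a_n)\to X$. The source is the quotient of $S^{2n+1}$ by a circle, so it is simply connected as an orbifold. The covering is therefore universal, and $X$ is the quotient by its finite group of deck transformations. \hfill$\Box$

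\subsection{Proof of Theorem 1.4}

Put $n=d-1$, and assume that $\mld_o(Y)>n$. After rescaling the grading, we may suppose that $\C^*$ acts effectively. Then $X=(Y\setminus\{o\})/\C^*$ is an orbifold of dimension $n$, and $Y\setminus\{o\}=\Lambda^\times$ for an ample line bundle $\Lambda$ on $X$. We first show that $X$ satisfies condition (2) of Theorem 1.2, using the comparison of discrepancies and indices from \cite{LZ}.

For some $m>0$ the sheaf $\O(mK_Y)$ is invertible. Being graded, it is generated by a homogeneous form $\Omega$, whose weight we write as $mI$. Contraction with the Euler field gives $\O(-mK_X)\cong\Lambda^{mI}$.

Take a chart of the total space of $\Lambda^{-1}$, with base coordinates $z_1,\dots,z_n$ and fiber coordinate $u$. In this chart $\Omega$ is a unit times
$$
u^{mI}\Big(dz_1\wedge\dots\wedge dz_n\wedge\frac{du}{u}\Big)^{\otimes m}.
$$
Consider the monomial valuation with rational weights $\beta_i\geq0$ on $z_i$ and $\beta_0>0$ on $u$. Suppose that it takes integer values on $\C(Y)$. Its restriction to $\C(Y)$ is then $c\cdot\operatorname{ord}_F$, where $c\geq1$ is an integer and $F$ is a prime divisor over $Y$ with center $o$. By the ramification formula, $c$ times the log discrepancy of $F$ equals $I\beta_0+\sum_{i\geq1}\beta_i$. Hence
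$$
n<\mld_o(Y)\leq I\beta_0+\sum_{i=1}^n\beta_i .
\leqno(3.4.1)
$$
Taking $\beta_0=1$ and all other weights zero gives $I>0$. So $X$ is Fano.

Now let $f:C_r\to X$ be a teardrop, with $f^*\Lambda\cong\O(k)$. Then $k>0$ and $-K_X\cdot f=Ik/r$. Choose the chart at $f(\infty)$ so that $\mu_r$ acts on the functions $z_i$ and $u$ by the characters $\xi^{-a_i}$ and $\xi^k$. Put
$$
\beta_0=k/r,\qquad \beta_i=1-a_i/r .
$$
Every $\mu_r$-invariant monomial has integral weight. The valuation therefore takes integer values on $\C(Y)$, and (3.4.1) reads $\lambda(f)>n$. Since $\lambda(f)$ is an integer, $\lambda(f)\geq n+1$.

By Theorem 1.2, there is a finite covering $\P(a_0,\dots,a_n)\to X$. The pull-back of $\Lambda$ is a positive power of $\O(1)$. So the covering lifts to a finite unramified covering
$$
\C^d\setminus0\to Y\setminus\{o\}.
$$
The source is simply connected, and $Y$ is normal. Hence $Y=\C^d/G$ for a finite group $G$ acting freely away from the origin. We may linearize the action near the origin.

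Suppose that $1\neq\gamma\in G$. Write the eigenvalues of $\gamma$ as $e^{2\pi i\alpha_j}$ with $0<\alpha_j<1$. The monomial valuations with weights $(\alpha_j)$ and $(1-\alpha_j)$ take integer values on invariant functions. As in (3.4.1), they give
$$
\mld_o(Y)\leq\min\Big(\sum_j\alpha_j,\ \sum_j(1-\alpha_j)\Big)\leq\frac d2\leq d-1,
$$
contrary to our assumption. So $G$ is trivial and $Y$ is smooth. \hfill$\Box$

\end{document}
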